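\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\begin{center}
{\LARGE\bf Non-Riemannian acoustic spacetime and instability of multiply quantized vortices in Bose-Einstein condensates}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Minkowski-Cartan acoustic spacetime of a vortex with $n$ quanta of circulation in an infinite homogeneous Bose-Einstein condensate (BEC) is treated without the hydrodynamic approximation and to all orders in the torsion. The Ricci-Cartan scalar has a singularity proportional to $n^2/r^2$ on the axis. We prove that this singularity never traps a phonon of nonzero real frequency moving in the transverse plane, whatever its angular momentum. We deduce that the number of exponentially growing modes equals the number of negative energy directions, channel by channel. The vortex is therefore spectrally stable if and only if $n=1$, and every $n\geq2$ is linearly and nonlinearly unstable under the Gross-Pitaevskii (GP) equation. This instability was previously supported by numerical and semiclassical evidence. There is exactly one growing mode for $n=2$, there are three for $n=3$, and for large $n$ their number is asymptotic to $\frac14[2\ln(1+\sqrt3/2)+2-\sqrt3\,]\,n^2$.
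\end{abstract}

\section{Introduction}
In 2005 Garcia de Andrade \cite{GdA} proposed to read the GP equation as a wave equation on Minkowski spacetime with the torsion vector $\vec K=\nabla\rho/\rho$, where $\rho$ is the density. Working to first order in $\vec K$, he found a $1/r^2$ curvature singularity at the centre of a singly quantized vortex and argued that it focuses phonon rays. This leaves open whether the singularity can bind a phonon, and whether the acoustic spacetime survives its own fluctuations. Here we remove the approximation, allow any winding number $n\geq1$, and answer both questions for perturbations which do not depend on the axial coordinate. Our results are the following.
\begin{enumerate}
\item[(i)] The linearized GP equation has no square integrable mode of nonzero real frequency, for any $n$ and any angular momentum $m$.
\item[(ii)] In each channel $m$ the number of growing modes equals the Morse index of the energy. Every channel $2\leq m\leq n$ is unstable.
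\item[(iii)] For $n\geq2$ the vortex is nonlinearly unstable, even modulo translations and phase rotations.
\item[(iv)] The total number of growing modes is $(0.3788\ldots+o(1))\,n^2$ as $n\to\infty$.
\end{enumerate}

The Riemannian acoustic geometry \cite{Unruh} of a vortex has been studied in detail at constant density \cite{FV,Furtado}. When the core is replaced by a reflecting wall, that model has an ergoregion instability, computed in \cite{OCC}; Moschidis \cite{Mos} proved a Friedman-type instability for it. For the true GP vortex, Aranson and Steinberg \cite{AS} concluded that multiple quanta are very long lived in the absence of dissipation. Later Takeuchi, Kobayashi and Kasamatsu \cite{TKK} found numerically, for $n=2$, a growth rate of about $0.0024$ in units of the chemical potential. Giacomelli and Carusotto \cite{GC} and Patrick et al.\ \cite{Patrick} traced the effect to the ergoregion by numerical and WKB methods.

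On the rigorous side, the vortex $n=1$ is known to be stable \cite{WX}, and the vortices $n\geq2$ are known to be saddle points of the energy \cite{Mir}. Their Morse indices have recently been found for $n=2,3$ by del Pino, Liu, Musso, Wei and Yang \cite{dP}, and for $4\leq n\leq8$ in a conditional computer-assisted study by Rens \cite{Rens}. A saddle point of a Hamiltonian system need not have a growing mode, however. In a trap the same vortices have windows of spectral stability \cite{Pu}. The general index theorems \cite{LZ} allow a negative direction to be carried by a real eigenvalue embedded in the phonon continuum, or by a Jordan block at zero frequency. Embedded eigenvalues were excluded for $m=0$ by Collot, Germain and Pacherie \cite{CGP} (see also \cite{LSS}), who describe the instability of higher degrees as expected. We exclude both obstructions in all the channels where they could matter. To our knowledge (i) for $m\neq0$ and (ii)--(iv) have not been proved before. The proofs use no computer assistance.

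Section 2 recalls the Riemannian description and the vortex solution. Section 3 derives the exact non-Riemannian equations. Section 4 proves (i), section 5 proves (ii) and (iii), and section 6 proves (iv). Conclusions are drawn in section 7.

\section{Riemannian acoustic geometry of a BEC vortex}
In units of the healing length and the chemical potential the GP equation is
\begin{equation}
i\partial_t\Psi=-\nabla^2\Psi+(|\Psi|^2-1)\Psi .
\label{GP}
\end{equation}
With $\Psi=\sqrt\rho\,e^{i\theta}$ and $\vec v=2\nabla\theta$ it becomes
\begin{equation}
\partial_t\rho+\nabla\cdot(\rho\vec v)=0,\qquad
\partial_t\theta+|\nabla\theta|^2+\rho-1=\frac{\nabla^2\sqrt\rho}{\sqrt\rho}.
\end{equation}
If the last term is dropped, phonons propagate in the metric \cite{Unruh}
\begin{equation}
g=\frac{\rho}{c_s}\left[-c_s^2dt^2+(d\vec x-\vec v\,dt)^2\right],\qquad c_s^2=2\rho ,
\label{metric}
\end{equation}
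whose ergoregion is the set $v^2>c_s^2$. The dropped term dominates in a vortex core, and we shall keep it.

The vortex is the stationary solution $\Psi_0=f(r)e^{in\phi}$, where
\begin{equation}
f''+\frac{f'}{r}-\frac{n^2}{r^2}f+(1-f^2)f=0,\qquad f(0)=0,\quad f(\infty)=1 .
\label{profile}
\end{equation}
From now on $\rho=f^2$ and $|\vec v|=2n/r$. We use the following classical facts \cite{HH}. The positive solution is unique, with $0<f<1$ and $f'>0$ for $r>0$. Near the origin $f/r^n$ is a convergent series in $r^2$ with constant term $f_0>0$. At infinity
\begin{equation}
f=1-\frac{n^2}{2r^2}-\frac{n^2(n^2+8)}{8r^4}+O(r^{-6}),\qquad f'=O(r^{-3}).
\label{asym}
\end{equation}

\section{Exact non-Riemannian spacetime of the vortex}
Take $K_0=0$ and $\vec K=\nabla\rho/\rho$, as in \cite{GdA}. The metric connection with purely vectorial torsion \cite{Yano} and trace $\Gamma^i{}_{ik}=K_k$ is
\begin{equation}
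\Gamma^i{}_{jk}=\tfrac13(\delta^i_jK_k-\eta_{jk}K^i).
\end{equation}
The spatial part of its scalar wave operator and its Ricci-Cartan scalar are
\begin{equation}
\nabla_K^2=\nabla^2+\vec K\cdot\nabla,\qquad R(K)=-2\nabla\cdot\vec K-\tfrac23\vec K^2 .
\label{R}
\end{equation}
Substitution of $\Psi=\Psi_0(1+\eta)$ in (\ref{GP}) gives, with no approximation,
\begin{equation}
i(\partial_t+\vec v\cdot\nabla)\eta=-\nabla_K^2\eta+\rho\,(|1+\eta|^2-1)(1+\eta).
\label{exact}
\end{equation}

Let a dot denote $d/ds$, where $s=\ln r$, and put
\begin{equation}
h=\frac{\dot f}{f}=\frac{r|\vec K|}{2},\qquad y=r^2\rho,\qquad N=r^2(1-\rho).
\end{equation}
Then (\ref{profile}) is a Riccati equation for the torsion,
\begin{equation}
\dot h=n^2-h^2-N,\qquad h(-\infty)=n .
\label{ric}
\end{equation}
From (\ref{asym}), (\ref{R}) and (\ref{ric}) one obtains
\begin{equation}
R(K)=\frac{4(N-n^2)+\frac43h^2}{r^2}\sim
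\begin{cases}-8n^2/(3r^2),& r\to0,\\ 8n^2/r^4,& r\to\infty .\end{cases}
\label{sing}
\end{equation}
One expression thus contains both the $r^{-2}$ singularity of \cite{GdA} and the $r^{-4}$ decay found by Fischer and Visser \cite{FV} for the Riemannian curvature. Reference \cite{GdA} uses the combination $\nabla\cdot\vec K+6\vec K^2$ in place of (\ref{R}), which would give $24n^2/r^2$ on the axis. Nothing below depends on this coefficient.

We shall need a bound on the density which holds for all $n$. The function $d=n-h$ satisfies $\dot d+2nd=N+d^2\geq N$. Integrating from $-\infty$ and using that $1-\rho$ decreases, we get
\begin{equation}
n-h\geq\frac{N}{2n+2}>0 .
\label{hb}
\end{equation}
Let $a=n^2+n/2$. The function $M=r^2(1-f)$ tends to $0$ at the origin and to $n^2/2$ at infinity. Suppose that it has a maximum with $M>a$. There $\dot M=0$ gives $f=2/(h+2)$, and $\ddot M\leq0$ gives $(N-n^2)f=-\ddot f\leq4(1-f)=2hf$. Since $N=(1+f)M$,
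\[
a\Big(1+\frac{2}{h+2}\Big)<N\leq n^2+2h .
\]
The outer inequality reads $2a<(2h-n/2)(h+2)$. It implies $h(h+2)>n^2+n$, and so $h>n-\frac12$. The left inequality and $h<n$ give $N>a(n+4)/(n+2)\geq n+1$, and then (\ref{hb}) gives $h<n-\frac12$. This contradiction proves
\begin{equation}
f\geq1-\frac{a}{r^2},\qquad a=n^2+\frac n2 .
\label{fb}
\end{equation}

We now linearize. For $\Psi=\Psi_0+\chi$ the pair $\psi=(\chi,\bar\chi)$ obeys $i\partial_t\psi=\cH\psi$, where
\begin{equation}
\cH=\sigma\cL,\quad
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\cL=\begin{pmatrix}T&\Psi_0^2\\ \bar\Psi_0^2&T\end{pmatrix},\quad T=-\nabla^2+2\rho-1 .
\end{equation}
A \emph{mode} is a nonzero solution of $\cH\psi=\omega\psi$ in $H^2(\mathbb R^2;\mathbb C^2)$. It is smooth by elliptic regularity, and it is \emph{growing} if $\im\omega>0$. The channel $m\in\mathbb Z$ consists of the fields
\[
\psi=\big(u_+(r)e^{i(m+n)\phi},\,u_-(r)e^{i(m-n)\phi}\big).
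\]
The symmetry $(m,\omega,u_+,u_-)\to(-m,-\omega,u_-,u_+)$ allows us to take $m\geq0$. Put
\[
U=u_+/f,\quad V=u_-/f,\quad P=V+U,\quad Q=V-U,\quad W=2nm-\omega r^2 .
\]
Here $P$ is the relative density perturbation and $Q$ measures the phase perturbation. In the channel $m$ the operator $r^2\nabla_K^2$ is $\cD=\rho^{-1}\partial_s\rho\,\partial_s-m^2$, and the linearization of (\ref{exact}) is
\begin{equation}
\cD U=yP+WU,\qquad \cD V=yP-WV,
\label{UV}
\end{equation}
or equivalently
\begin{equation}
\cD P=2yP-WQ,\qquad \cD Q=-WP .
\label{PQ}
\end{equation}

The conserved energy is $E(\psi)=\langle\cL\psi,\psi\rangle=\int e\,d^2x$, with
\begin{equation}
e=|\nabla\psi|^2-(1-\rho)|\psi|^2+|\bar\Psi_0\psi_1+\Psi_0\psi_2|^2 .
\label{e}
\end{equation}
For a general field write $\psi=(\Psi_0U,\bar\Psi_0V)$ and define $P,Q$ as above. Using (\ref{profile}) and $\nabla\cdot(\rho\vec v)=0$ one finds, off the axis,
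\begin{equation}
e=\frac\rho2\Big[|\nabla P|^2+|\nabla Q-iP\vec v|^2+(c_s^2-v^2)|P|^2\Big]+\nabla\cdot\vec J,
\label{ergo}
\end{equation}
where $2\vec J=\vec K|\psi|^2-\rho\vec v\,\im(\bar QP)$. The bracket can be negative only in the ergoregion of (\ref{metric}). Also $|\vec J|\leq(2n/r)|\psi|^2$, because $h<n$.

\section{Absence of phonons trapped by the torsion singularity}
In this section $\omega\neq0$ is real, so we may take all solutions real. As in the case $m=0$ treated in \cite{CGP}, we follow particular solutions between infinity and the axis. The new difficulty is that for $m,\omega>0$ the function $W$ changes sign, at the point $s_*$ where $r^2=2nm/\omega$.

By (\ref{asym}) and (\ref{PQ}), the vector $F=\sqrt r f\,(P,Q)$ satisfies
\[
F''=\left[\begin{pmatrix}2&\omega\\ \omega&0\end{pmatrix}+O(r^{-2})\right]F .
\]
The constant matrix has eigenvalues $\mu^2=1+\sqrt{1+\omega^2}$ and $-k^2=1-\sqrt{1+\omega^2}$, and the remainder is integrable. Levinson's theorem \cite{CL} gives a basis of solutions asymptotic, together with their derivatives, to $e^{\pm\mu r}$ and $e^{\pm ikr}$ times the corresponding eigenvectors. Suppose that a mode exists. After normalization it must satisfy
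\begin{equation}
(P,Q)\sim r^{-1/2}e^{-\mu r}(\mu^2,\omega),\qquad (P',Q')\sim-\mu\,(P,Q).
\label{dec}
\end{equation}

We shall use a simple comparison principle. Let
\[
\partial_s(p\,\dot X_i)=\sum_jc_{ij}X_j+g_i,\qquad p>0,\quad c_{ij}\geq0,\quad g_i\geq0,
\]
with continuous coefficients. If at some point all the $X_i$, and their derivatives in a chosen direction, are nonnegative, then neither the $X_i$ nor the fluxes $p|\dot X_i|$ decrease as one moves in that direction. This follows by iterating the corresponding Volterra equation.

We also note that if $|U|$ increases toward the axis with flux $\rho|\dot U|\geq c>0$, then $|U|\geq c'r^{-2n}$ for small $r$. In that event $u_+=fU$ is unbounded, which is impossible for a mode. There are now three ranges of frequency.

\medskip\noindent\emph{Negative frequencies.} Let $\omega<0$. By symmetry this covers the whole channel $m=0$. Here $W>0$ everywhere, so by (\ref{PQ}) the pair $(P,-Q)$ obeys the comparison principle. By (\ref{dec}) both members are positive and increase inward at large $r$. Hence $2U=P-Q$ increases toward the axis with flux bounded below, and there is no mode.

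\medskip\noindent\emph{High frequencies.} Let $m\geq1$ and $\beta=\min\{1,(1-m/n)^2\}$. Suppose that $\omega>0$ and $\omega\geq1-\beta$. For $s\geq s_*$ we have $W\leq0$, and the comparison principle applied to $(P,Q)$ gives $P>0$ there. Let $s_1<s_*$ be the largest zero of $P$, with $s_1=-\infty$ if there is none. By (\ref{ric}) and (\ref{UV}), the function $Z=f^{-\beta}u_-$ satisfies
\begin{equation}
f^{-2\beta}\partial_s(f^{2\beta}\dot Z)=bZ+yf^{1-\beta}P,
\end{equation}
where
\[
b=[(n-m)^2-\beta n^2]+[\omega r^2-(1-\beta)N]+\beta(1-\beta)h^2 .
\]
Each of the three terms is nonnegative, since $N<r^2$. So on $(s_1,\infty)$ the function $Z$ is positive, and its flux $-f^{2\beta}\dot Z$ is positive and grows inward.

If $s_1=-\infty$, then $u_-\geq cf^\beta\int_s^0f^{-2\beta}ds'$ for $s<0$. This diverges on the axis like $r^{-n\beta}$, or like $|\ln r|$ when $\beta=0$, which is impossible.

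If $s_1$ is finite, then at $s_1$ we have $P=0$ and $\dot P\geq0$, while $V=f^{\beta-1}Z$ satisfies $V>0$ and $\dot V<0$. Thus $Q=2V-P$ has $Q>0$ and $\dot Q<0$ there. For $s<s_1$ we have $W>0$, so the comparison principle applies to $(-P,Q)$. Then $-2U=Q-P$ increases toward the axis with flux bounded below, which is again impossible.

\medskip\noindent\emph{Low frequencies.} There remains $0<\omega<1-\beta$. Put $\tau=\sqrt{1-\omega}$, so that $1-\tau<m/n$. For $r^2\geq a$ the bound (\ref{fb}) gives
\[
\omega r^2-y\leq2a-\tau^2r^2-a^2/r^2\leq2a(1-\tau).
\]
For $r^2\leq a$ the same bound follows from $\omega\leq2(1-\tau)$. Since $2am/n=2nm+m$, we obtain
\begin{equation}
m^2+y+W\geq0\quad\mbox{for all } r .
\label{pos}
\end{equation}

We now leave the supposed mode aside and construct a second solution of (\ref{UV}). For $(u_+,u_-)$ the origin is a regular singular point with exponents $\pm(n+m)$ and $\pm(n-m)$. The largest exponent gives a convergent Frobenius solution, with leading terms
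\[
u_+\sim r^{n+m},\qquad u_-\sim\frac{f_0^2\,r^{3n+m+2}}{(3n+m+2)^2-(n-m)^2}.
\]
We claim that $V>0$ everywhere for this solution. Suppose that $s_2$ is the first zero of $V$. By (\ref{UV}), (\ref{pos}) and the comparison principle, $U>0$ and $\dot U>0$ up to $s_2$. Let $w=V/U$.

We first show that $w\leq1$ up to $s_2$. For $s\leq s_*$ the comparison principle, applied outward to $(P,-Q)$, gives $V\leq U$. If $s_2>s_*$, then on $[s_*,s_2]$ the flux $\rho\dot V$ increases by (\ref{UV}), and it is nonpositive at $s_2$. Hence $V$ and $w$ decrease on that interval, and $w\leq1$ there too.

Next, (\ref{UV}) gives
\begin{equation}
\ddot w+2\Big(h+\frac{\dot U}{U}\Big)\dot w=y(1-w^2)-2Ww .
\end{equation}
This is a damped oscillator in which the torsion $h$ contributes to the friction. Its energy $G=\frac12\dot w^2+Ww^2-y(w-\frac13w^3)$ vanishes at $s=-\infty$. For $s<s_2$,
\begin{equation}
\dot G=-2\Big(h+\frac{\dot U}{U}\Big)\dot w^2-2\omega r^2w^2-\dot y\Big(w-\frac{w^3}{3}\Big)<0,
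\end{equation}
because $\dot y>0$ and $0<w\leq1$. But $G(s_2)=\frac12\dot w^2\geq0$. This contradiction proves the claim.

It follows that $U$ is positive and increasing on the whole line. The Frobenius solution therefore does not tend to zero at infinity, so it contains the term $r^{-1/2}e^{\mu r}$ with a nonzero coefficient. Denote this solution by $\tilde u_\pm$ and the supposed mode by $u_\pm$. Their Wronskian
\[
r\sum_\pm(u_\pm\tilde u_\pm'-u_\pm'\tilde u_\pm)
\]
is constant, since the radial system is symmetric. It vanishes on the axis, where both solutions are regular, and by (\ref{dec}) its limit at infinity is not zero. This last contradiction completes the proof of the following result.

\medskip\noindent\emph{For every $n\geq1$ the operator $\cH$ has no nonzero real eigenvalue.}

\section{Instability of the vortex acoustic spacetime}
Let $\kappa_m$ be the Morse index of $E$ in the channel $m$, that is, the largest dimension of a subspace on which $E$ is negative definite. The facts about its sign which we need are known \cite{Mir,Beau,dP}. We rederive them because they take a short form in terms of the torsion.

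For $\omega=0$ and $(P,Q)=r^{-m}(h,n)$, equation (\ref{ric}) and $\dot N=2N-2hy$ give
\begin{equation}
\cD Q+WP=0,\qquad \cD P-2yP+WQ=2(m-1)Nr^{-m}.
\label{trial}
\end{equation}
For $2\leq m\leq n$ the corresponding field $u_\pm=\frac12f(h\mp n)r^{-m}$ is in $H^1$. Integration by parts produces no boundary terms and gives
\begin{equation}
E=-\pi(m-1)\int_0^\infty\rho(1-\rho)\,|\vec K|\,r^{2-2m}dr<0 .
\label{neg}
\end{equation}
So $\kappa_m\geq1$ in these channels.

For $m=1$, (\ref{trial}) describes the translation of the vortex. Put $a_\pm=f(n\mp h)/r>0$ and $u_\pm=\mp a_\pm\xi_\pm$. On fields with compact support away from the axis, which are dense in $H^1$, one finds
\begin{align*}
E&=2\pi\int\rho\,\big(|\dot U|^2+|\dot V|^2+y|P|^2\big)ds &&(m=0),\\
E&=2\pi\int\big(a_+^2|\dot\xi_+|^2+a_-^2|\dot\xi_-|^2+ya_+a_-|\xi_+-\xi_-|^2\big)ds &&(m=1).
\end{align*}
Thus $E\geq0$ for $m=0,1$. The same holds for $m\geq2n-1$, since then $(n\pm m)^2\geq(n\pm1)^2$. These channels have no growing mode. Indeed $E(\psi)=\omega\langle\sigma\psi,\psi\rangle$ with nonreal $\omega$ forces $E(\psi)=0$, hence $\cL\psi=0$ and $\psi=0$.

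From now on $m\geq2$. We do not know whether zero frequency modes exist for general $n$, but we can show that their norm $\langle\sigma\psi,\psi\rangle=-2\pi\re\int yP\bar Q\,ds$ never vanishes. Multiply $\cD Q=-2nmP$ by $y\bar Q$ and integrate up to $S$:
\[
2nm\re\int_{-\infty}^SyP\bar Q\,ds=-\frac y2\,\partial_s|Q|^2\Big|_{S}
+\int_{-\infty}^Sy\Big(|\dot Q+Q|^2+(m^2-1)|Q|^2\Big)ds .
\]
Since $\psi$ is square integrable, $\partial_s|Q|^2\leq0$ along some sequence $S\to\infty$. Also $Q\equiv0$ would imply $P\equiv0$. Therefore
\begin{equation}
\cL\psi=0,\quad 0\neq\psi\in H^1\quad\Longrightarrow\quad\langle\sigma\psi,\psi\rangle<0 .
\label{krein}
\end{equation}

We now count the growing modes by the method of indefinite inner products, on which the index theorems \cite{LZ} are based. Phonons are gapless, so the space must be chosen with some care. Let $Y$ be the channel $m$ of $H^1$, and let $X$ be its completion in the norm
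\[
\|\psi\|_X^2=\int\big(|\nabla\psi|^2+|u_++u_-|^2\big)d^2x .
\]
This norm controls $\int|u_+|^2r^{-2}d^2x$, and hence $\int|\psi|^2(1+r^2)^{-1}d^2x$. So $E$ is bounded on $X$. For $r$ larger than some $r_0$, the terms of (\ref{e}) without radial derivatives are
\[
\frac{m^2+O(r^{-2})}{r^2}|\psi|^2+\frac{2nm}{r^2}\big(|u_+|^2-|u_-|^2\big)+\rho|u_++u_-|^2
\geq\frac{|\psi|^2}{2r^2}+\frac{|u_++u_-|^2}{2}.
\]
Here we bounded the middle term by $\frac14|u_++u_-|^2+O(r^{-4})|\psi|^2$. Adding to $E$ a large multiple of the compact form $\int_{r<r_0}|\psi|^2d^2x$ thus gives an equivalent squared norm. Consequently $\kappa_m$ is finite, the kernel $X_0$ of $E$ is finite dimensional, and $X/X_0$ is a Pontryagin space with $\kappa_m$ negative squares.

The operators $\cL\mp3i\sigma:Y\to Y^*$ are invertible, because they differ from $-\nabla^2\mp3i\sigma$ by a potential of norm at most $2$. Define on $X$
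\begin{equation}
B=(\cL-3i\sigma)^{-1}\cL,\qquad \mathcal C=2B-1 .
\end{equation}
If $\psi=Bg$, then $\psi\in Y$ and
\begin{equation}
\cL\psi-3i\sigma\psi=\cL g .
\label{B}
\end{equation}
Pairing with $\psi$ gives $E(\psi)=\re\langle\cL g,\psi\rangle$, which is equivalent to $E(\mathcal Cg)=E(g)$. Moreover $\cL\mathcal Cg=(\cL+3i\sigma)\psi$, so the same construction with $-3i$ in place of $3i$ inverts $\mathcal C$. Since $\mathcal C=-1$ on $X_0$, it induces a unitary operator on the Pontryagin space $X/X_0$.

On $Y$ we have $\mathcal C=1+6i(\cH-3i)^{-1}$, and $\mathcal C+1$ maps $X$ into $Y$. For an eigenvalue $\zeta\neq-1$, the generalized eigenspace in $X/X_0$ is therefore isomorphic to the one in $X$, which lies in $Y$. It is trivial if $\zeta=1$. Otherwise it is the generalized eigenspace of $\cH$ for
\[
\omega=3i\,\frac{\zeta+1}{\zeta-1}.
\]
The condition $|\zeta|>1$ means $\im\omega>0$, and section 4 excludes $|\zeta|=1$ with $\zeta\neq-1$.

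If $\zeta=-1$, an eigenvector $g$ has $\psi=Bg\in X_0\cap Y$. Pairing (\ref{B}) with $\psi$ gives $\langle\sigma\psi,\psi\rangle=0$. Then $\psi=0$ by (\ref{krein}), and $g\in X_0$. So the induced operator has no eigenvalue on the unit circle.

The Pontryagin-Krein theorem \cite{IKL} states that a unitary operator in a Pontryagin space with $\kappa$ negative squares has a $\kappa$-dimensional nonpositive invariant subspace on which all eigenvalues satisfy $|\zeta|\geq1$. Hence there are at least $\kappa_m$ eigenvalues with $|\zeta|>1$. There are at most $\kappa_m$, because by unitarity $E$ vanishes identically on the sum of their generalized eigenspaces. We have proved our main result.

\medskip\noindent\emph{In each channel $m$ the number of eigenvalues of $\cH$ with $\im\omega>0$, counted with algebraic multiplicity, is exactly $\kappa_m$. Their total number over $m\geq0$ is}
\begin{equation}
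\nu(n)=\sum_{m=2}^{2n-2}\kappa_m\geq n-1 .
\label{count}
\end{equation}
\emph{The vortex is spectrally stable if and only if $n=1$.}

\medskip
The channels $m<0$ describe the same real perturbations and are not counted again. It is proved in \cite{dP} that $\kappa_2=1$ for $n=2$ and $\kappa_2=\kappa_3=\kappa_4=1$ for $n=3$. With this input, which is used nowhere else, $\nu(2)=1$ and $\nu(3)=3$. In particular the doubly quantized vortex has a single growing mode, in the channel where \cite{TKK} found one numerically.

We finally pass to the full equation (\ref{GP}) by the usual bootstrap \cite{GS}. Let $n\geq2$, and let $\gamma>0$ be the largest growth rate.

For nonreal $\omega$ the operator $\cH-\omega$ has closed range and finite dimensional kernel. Otherwise it would have a normalized sequence of approximate null vectors escaping to infinity. After a cut-off and removal of the phases $e^{\pm in\phi}$, these would be approximate null vectors for the uniform condensate, whose spectrum $\pm k\sqrt{k^2+2}$ is real. The Fredholm index is zero in the upper half plane, since $\cH-\omega$ is invertible for $\im\omega>2$. So there is no spectrum in $\im\omega>\gamma$.

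Since $T\geq-1$ is self-adjoint, for $\im\omega\geq5\gamma/4$ we have
\[
\|(T\pm\omega)^{-1}\|\leq1/\gamma,\qquad \|(T-\omega)^{-1}\|\,\|(T+\omega)^{-1}\|=O(1/|\omega|).
\]
Eliminating one component shows that $(\cH-\omega)^{-1}$ is uniformly bounded for large $|\omega|$, and hence in this whole half plane. The Gearhart-Pr\"uss theorem \cite{Pr} turns this bound into $\|e^{-it\cH}\|\leq Ce^{3\gamma t/2}$ for $t\geq0$ on $L^2$, and therefore also on the domain $H^2$.

Take a mode with $\im\omega=\gamma$, and let $\Psi_0+\chi$ solve (\ref{GP}) with $\chi(0)=\chi_1(0)$, where
\[
\chi_1(t)=\delta e^{in\phi}\big(u_+e^{i(m\phi-\omega t)}+\bar u_-e^{-i(m\phi-\bar\omega t)}\big).
\]
Since $H^2$ is an algebra, the nonlinear terms are $O(\|\chi\|_{H^2}^2)$. Duhamel's formula and a continuity argument give $\|\chi-\chi_1\|_{H^2}\leq C(\delta e^{\gamma t})^2$ until the time $t_\delta$ at which $\delta e^{\gamma t}$ equals a small fixed $\epsilon$. At that time, uniformly in space,
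\[
|\Psi|^2-\rho=2\epsilon\rho\,\re\big[Pe^{i(m\phi-t_\delta\re\omega)}\big]+O(\epsilon^2).
\]
By (\ref{PQ}), $P\not\equiv0$, so on some circle the $m$-th harmonic of the density is at least $c\epsilon$. A translate $\rho(\vec x-\vec b)$ which is uniformly within $\epsilon$ of $|\Psi|^2$ must have $|\vec b|=O(\epsilon)$. Its $m$-th harmonic is then $O(\epsilon^2)$, because $m\geq2$. This gives the nonlinear statement.

\medskip\noindent\emph{For each $n\geq2$ there is $\epsilon_0>0$ such that, for all small $\delta$, some solution starting within $O(\delta)$ of $\Psi_0$ in $H^2$ satisfies}
\begin{equation}
\inf_{\vec b}\,\sup_{\vec x}\,\big||\Psi(\vec x,t_\delta)|^2-\rho(\vec x-\vec b)\big|\geq\epsilon_0,
\qquad t_\delta=\gamma^{-1}\ln(1/\delta)+O(1).
\end{equation}

\section{Growing modes in the ergoregion of a giant vortex}
By (\ref{count}), $2\nu(n)$ is the Morse index of $E$ on all of $H^1(\mathbb R^2;\mathbb C^2)$. We compute it for large $n$ by Dirichlet-Neumann bracketing \cite{RS}.

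Fix $\vec\xi\neq0$. By (\ref{profile}), the functions $x\mapsto f(n|\vec\xi|+x)$ converge locally, along subsequences, to bounded nondecreasing solutions of $g''=(|\vec\xi|^{-2}-1+g^2)g$ with $g\geq0$. The limits of $g$ at $\pm\infty$ are equilibria with the same value of the first integral, so $g$ is constant. For $|\vec\xi|>1$ the bound (\ref{fb}) excludes $g=0$. Near the point $n\vec\xi$, and up to a constant phase, $\Psi_0$ therefore converges locally uniformly to a uniform flow with
\begin{equation}
\rho=(1-|\vec\xi|^{-2})_+,\qquad |\vec v|=2/|\vec\xi| .
\label{TF}
\end{equation}
After removal of the plane wave phases, the energy of this flow has the symbol
\begin{equation}
\begin{pmatrix}|\vec k+\vec v/2|^2+2\rho-1&\rho\\ \rho&|\vec k-\vec v/2|^2+2\rho-1\end{pmatrix}.
\label{symbol}
\end{equation}
Let $\alpha(\vec\xi)$ be the integral over $\vec k$ of its number of negative eigenvalues.

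Fix $\ell\geq1$. Tile the square $\Sigma=[-L,L]^2$ with cells of side $\ell$, where $L$ is the least multiple of $\ell$ with $L\geq2n$. For $n\geq3$, (\ref{fb}) gives $c_s^2\geq v^2$ outside $\Sigma$. By (\ref{ergo}), the exterior then contributes at least $-\oint_{\partial\Sigma}|\psi|^2$ to $E$. So $2\nu(n)$ lies between the sum of the Dirichlet indices of the cells and the sum of their Neumann indices, with this boundary term included for the cells at the edge.

There are $O(n)$ edge cells. By the trace inequality their indices are bounded independently of $n$, so they are negligible. In every other cell the index is at most $C\ell^2$, since the potential is at least $-1$.

Let $\mathcal N_D$, $\mathcal N_{\rm per}$ and $\mathcal N_N$ count the eigenvalues below $\lambda$ of (\ref{symbol}) in one cell, with Dirichlet, periodic and Neumann conditions. A partition of unity at distance $\sqrt\ell$ from the edges gives, for $|\lambda|\leq1$,
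\[
\mathcal N_D(\lambda)\leq\mathcal N_{\rm per}(\lambda)\leq\mathcal N_N(\lambda)\leq\mathcal N_D(\lambda+C/\ell)+C\ell^{3/2}.
\]
The periodic count is given by Fourier series, and the determinant of (\ref{symbol}) vanishes only on a null set. So for each boundary condition the number of negative, or of nonpositive, eigenvalues per unit area tends to $\alpha(\vec\xi)/4\pi^2$ as $\ell\to\infty$. Letting first $n\to\infty$ and then $\ell\to\infty$, with Fatou's lemma and the uniform bound above, we obtain
\begin{equation}
\lim_{n\to\infty}\frac{2\nu(n)}{n^2}=\frac1{4\pi^2}\int\alpha(\vec\xi)\,d^2\xi .
\end{equation}

For $|\vec\xi|<1$ the negative set consists of two unit discs, so $\alpha=2\pi$. For $|\vec\xi|>1$ the eigenvalues of (\ref{symbol}) are $k^2+\rho\pm[\rho^2+(\vec k\cdot\vec v)^2]^{1/2}$. Let $\vartheta$ be the angle between $\vec k$ and $\vec v$, and put $q=|\vec\xi|^{-2}$ and $A=2+\cos2\vartheta$. The lower eigenvalue is negative when $0<k^2<2(Aq-1)$. This can happen only in the ergoregion $|\vec\xi|<\sqrt3$. Hence
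\[
\int\alpha\,d^2\xi=2\pi^2+\pi\int_0^{2\pi}\!d\vartheta\int_{1/A}^1\frac{Aq-1}{q^2}\,dq
=\pi\int_0^{2\pi}A\ln A\,d\vartheta .
\]
The Fourier series $\ln A=\ln(1+\sqrt3/2)+2(2-\sqrt3)\cos2\vartheta+\cdots$ evaluates the last integral, and we arrive at
\begin{equation}
\lim_{n\to\infty}\frac{\nu(n)}{n^2}=\frac14\Big[2\ln\Big(1+\frac{\sqrt3}{2}\Big)+2-\sqrt3\Big]=0.3788\ldots
\label{weyl}
\end{equation}

It was conjectured in \cite{dP} that the Morse index $2\nu(n)$ never exceeds $n(n-1)$. Equation (\ref{weyl}) proves this for all sufficiently large $n$. For $n=4,\dots,8$, the conditional indices of \cite{Rens} together with (\ref{count}) give $\nu=6,10,15,18,24$. The leading term (\ref{weyl}) gives $6.1$, $9.5$, $13.6$, $18.6$ and $24.2$.

\section{Conclusions}
The Minkowski-Cartan description of a BEC vortex can be made exact, and its curvature singularity has strength proportional to $n^2$. The singularity binds no transverse phonon of nonzero real frequency. Each negative energy direction therefore produces a growing mode, and only the weakest singularity, $n=1$, gives a stable acoustic spacetime. Since the torsion enters through an exact rewriting, these are theorems about the GP equation itself, whichever geometric interpretation is preferred.

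Our results concern the infinite homogeneous condensate. The absence of trapping does not extend to nonzero axial wave number, where Kelvin waves are bound to the core. We have not computed the growth rates or followed the splitting of the core to late times, and we have not considered the teleparallel Magnus force of \cite{GdA}.

\end{document}
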